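\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{enumerate}
\usepackage[parfill]{parskip}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bU}{\mathbf{U}}
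\newcommand{\bF}{\mathbf{F}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jap}[1]{\langle{#1}\rangle}
\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\norm}[1]{\lVert{#1}\rVert}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Radiation damping at threshold frequencies for 3D nonlinear Klein--Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
We study small solutions of three-dimensional nonlinear Klein--Gordon equations with bound states, allowing a harmonic of the bound state frequencies to fall exactly on the edge of the continuous spectrum. Under a non-vanishing condition of Fermi Golden Rule type we prove scattering in the energy space, and for a single bound state we find the leading term of its amplitude. For the cubic equation with the third harmonic at the threshold, the $t^{-1/4}$ law of Soffer and Weinstein is replaced by $t^{-1/5}$ in the defocusing case and by $t^{-1/8}$ in the focusing case. For radial potential wells the condition needed for the $t^{-1/5}$ law is always satisfied.
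\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{nlkg}
\partial_t^2u+B^2u+f(u)=0,\qquad B^2=H+m^2,\qquad H=-\Delta+V,
\end{equation}
for a real function $u$ on $\R\times\R^3$. Here $m>0$, the potential $V$ decays rapidly, and $f(u)=f_3u^3+\cO(u^4)$ with $f_3\neq0$, see Assumption~\ref{assump}. The continuous spectrum of $B$ is $[m,\infty)$.

Suppose for the moment that $f(u)=\pm u^3$ and that $B$ has a single eigenvalue $\omega\in(0,m)$, with normalized eigenfunction $\varphi$. The linear equation then has time-periodic solutions. The nonlinearity generates the harmonics $3\omega,5\omega,\ldots$, and those above $m$ carry energy to infinity. One therefore expects the amplitude
\begin{equation}\label{A-def}
A(t)=\tfrac12\bigl(\ip{\varphi}{u(t)}^2+\omega^{-2}\ip{\varphi}{\partial_tu(t)}^2\bigr)^{1/2}
\end{equation}
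to decay. Soffer and Weinstein \cite{SW} proved that it decays like $t^{-1/4}$ if $3\omega>m$ and a Fermi Golden Rule constant is positive. Lei, Liu and Yang \cite{LLY} obtained the rate $t^{-1/(2n-2)}$ when $(n-2)\omega<m<n\omega$ with $n$ odd. For several eigenvalues $\omega_1,\ldots,\omega_d$, Bambusi and Cuccagna \cite{BC} proved scattering of small solutions in the energy space. All these results require that none of the relevant combinations $\ell_1\omega_1+\dots+\ell_d\omega_d$, $\ell_j\in\mathbb{Z}$, be equal to $m$. This leaves a natural question.

Does the bound state still decay when a harmonic lies at the threshold, and how fast? Neither of the two usual mechanisms applies to such a harmonic. Its Golden Rule constant is zero, because the spectral density of $H$ vanishes at zero energy. It cannot be removed by the usual normal form either, because the required correction decays like $\abs{x}^{-1}$ and is not square integrable.

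We answer this question. Theorem~\ref{main1} gives scattering in the energy space for any number of simple eigenvalues, with no hypothesis on the position of the harmonics relative to $m$. Theorem~\ref{main2} states that for one eigenvalue and localized data of size $\eps$
\begin{equation}\label{law}
A(t)=\bigl(1+\cO(\eps^{1/20})\bigr)\bigl(A(0)^{-\nu}+\nu\Gamma t\bigr)^{-1/\nu}
\end{equation}
uniformly in $t\geq0$, with an explicit $\Gamma$. For $f(u)=\pm u^3$ and $n\omega=m$, $n$ odd, the exponent is
\begin{equation}\label{nu-intro}
\nu=2n-1\quad\text{if } f(u)=u^3,\qquad\qquad \nu=2n+2\quad\text{if } f(u)=-u^3.
\end{equation}
As in the works quoted above, we assume that finitely many explicit constants do not vanish. For $f(u)=u^3$, $3\omega=m$ and a radial well we verify this assumption, see Corollary~\ref{cor-well}.

Two features distinguish \eqref{nu-intro} from the known laws: the exponent can be odd, and it depends on the sign of the nonlinearity. The explanation is taken from the linear theory of Exner, Jensen and Kova\v{r}\'{\i}k \cite{EJK}, which builds on that of Jensen and Nenciu \cite{JN}. In \cite{EJK} the Schur--Lifschitz--Feshbach--Grushin (SLFG) reduction shows that, under a sign condition, a magnetic field of strength $\lambda$ moves a threshold eigenvalue into the continuum by an amount of order $\lambda^2$. The odd terms of the threshold resolvent expansion, evaluated at the shifted energy, then give a width of order $\abs{\lambda}^3$. In our problem the amplitude plays the role of $\lambda$. The harmonic is shifted by a positive multiple of $f_3A^2$. If $f_3>0$, it enters the continuum and radiates the power $cA^{2n+1}$ in place of the usual $cA^{2n}$. If $f_3<0$, it moves into the gap and the next harmonic takes over.

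The small parameter is now one of the unknowns, and this creates two difficulties. First, the energy balance controls only $\int A^{2n+1}dt$, whereas the Strichartz estimate for a localized source of size $A^n$ requires $\int A^{2n}dt$. We therefore put the $\abs{x}^{-1}$ tail of the harmonic, cut off at distance $A^{-1}$, into the approximate solution. The remaining source has $L^{6/5}$ norm of order $A^{n+1/2}$, which is exactly what the endpoint Strichartz estimate needs. Second, the response to this source takes a time of order $A^{-2}$ to build up, and for data in the energy space $A$ need not vary slowly. We freeze the amplitude only at times selected by a maximal function.

A few words on related work. The nonlinear Fermi Golden Rule goes back to Sigal \cite{Si}. Further results for \eqref{nlkg} away from the threshold can be found in \cite{AS,LLY2}, and quadratic nonlinearities are treated in \cite{LP}. The combination of Strichartz estimates with an energy balance follows \cite{BC}, and the polynomial part of our approximate solution is a refined profile in the sense of Cuccagna and Maeda \cite{CM}. Bursts of radiation from harmonics crossing the threshold were observed numerically for oscillons in \cite{DRS}. We know of no earlier theorem on radiation damping for \eqref{nlkg} with a harmonic at the threshold. Our statements include the other frequencies too, but it is the threshold case that we claim as new.

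Section~\ref{sec-not} fixes the notation and the hypotheses, and Section~\ref{sec-lin} collects the linear estimates. The reduction to the bound state amplitudes is carried out in Section~\ref{sec-red}. Theorems~\ref{main1} and~\ref{main2} are formulated and proved in Section~\ref{sec-main}.

%%%%%%%%%%%%%%%%%%%%%%
\section{Notation and assumptions}\label{sec-not}

We write $\norm{\cdot}_q$ for the norm of $L^q(\R^3)$ and $\jap{x}=(1+\abs{x}^2)^{1/2}$. For an integer vector $\ell$ we put $\abs{\ell}=\sum_j\abs{\ell_j}$.

\begin{assumption}\label{assump}
\
\begin{enumerate}[(1)]
\item $V$ is a real Schwartz function, and zero is neither an eigenvalue nor a resonance of $H$.
\item $H+m^2$ is strictly positive, and the eigenvalues $0<\omega_1<\dots<\omega_d<m$ of $B$, $d\geq1$, are simple. With $\omega=(\omega_1,\ldots,\omega_d)$ and $L=\lfloor m/\omega_1\rfloor+2$ we have $\ell\cdot\omega\neq0$ for all $\ell\in\mathbb{Z}^d$ such that $0<\abs{\ell}\leq2L$.
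\item $f\in C^\infty(\R;\R)$, $f(0)=f'(0)=f''(0)=0$, $f_3=f'''(0)/6\neq0$, and $f^{(j)}$ is bounded for each $j\geq3$.
\end{enumerate}
\end{assumption}

The arithmetic condition in (2) is empty for $d=1$, and it does not exclude $\ell\cdot\omega=m$.

Let $\varphi_j$ be real normalized eigenfunctions; they are Schwartz functions. Let $P_c$ be the projection onto their orthogonal complement. Pairs such as $\bu=(u,\partial_tu)$ are measured in the spaces
\begin{equation*}
\cH=H^1\times L^2,\qquad \cX_j=W^{j,6}\times W^{j-1,6},\qquad \cY_j=W^{j+2,6/5}\times W^{j+1,6/5}.
\end{equation*}
We abbreviate $\cX=\cX_0$ and $\cY=\cY_0$, and note that $\cY\subset\cH\subset\cX$. Equation \eqref{nlkg} is locally well posed in $\cH$ and conserves the energy
\begin{equation*}
E(\bu)=\tfrac12\norm{\partial_tu}_2^2+\tfrac12\norm{Bu}_2^2+\int_{\R^3}\int_0^{u(x)}f(s)\,ds\,dx .
\end{equation*}
Hence data of small size $\eps$ in $\cH$ give a global solution with $\sup_t\norm{\bu(t)}_{\cH}\lesssim\eps$.

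For $z\in\C^d$ we always write $a=\abs{z}$. For $\alpha=(\alpha^+,\alpha^-)\in\N_0^d\times\N_0^d$ let
\begin{equation*}
z^\alpha=z^{\alpha^+}\bar z^{\alpha^-},\qquad [\alpha]=\alpha^++\alpha^-,\qquad \lambda_\alpha=(\alpha^+-\alpha^-)\cdot\omega .
\end{equation*}
Multi-indices are ordered componentwise, $e_1,\ldots,e_d$ are the unit vectors, and $\mu\in\N_0^d$ is identified with $(\mu,0)$. We call $\alpha$ a \emph{threshold index} if $\abs{\lambda_\alpha}=m$.

Put $\cI=\{3,5,7,\ldots\}$ if $f$ is odd, and $\cI=\{3,4,5,\ldots\}$ otherwise. We say that $\mu\in\N_0^d$ is \emph{radiating} if $\abs{\mu}\in\cI$ and
\begin{equation*}
\text{either}\quad\mu\cdot\omega>m,\qquad\text{or}\quad \mu\cdot\omega=m\ \text{ and }\ f_3>0 .
\end{equation*}
Let $\cM$ be the set of minimal radiating indices, and define
\begin{align*}
\cA&=\{\alpha\mid \abs{\alpha}\in\cI,\ [\alpha]\text{ is not radiating or belongs to }\cM\},\\
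\cA_+&=\cM\cup\{\alpha\in\cA\mid\lambda_\alpha>m\}.
\end{align*}
For $\alpha\in\cA_+$ let $b_\alpha=a$ if $\lambda_\alpha=m$, and $b_\alpha=1$ otherwise. The strength of the radiation will be measured by
\begin{equation*}
\sigma_\alpha=b_\alpha^{1/2}\abs{z^\alpha},\qquad \sigma=\sum_{\mu\in\cM}\sigma_\mu .
\end{equation*}

\begin{lem}\label{lem-ind}
Let $a\leq1$.
\begin{enumerate}[\upshape(a)]
\item We have $\abs{\alpha}\leq L$ for $\alpha\in\cA$, and $a^{L+1/2}\lesssim\sigma\lesssim a^3$.
\item If $\alpha\in\cA$ and $[\alpha]\cdot\omega>m$, then $\abs{z^\alpha}\leq\sigma$. If $\abs{\alpha}\in\cI$ and $\alpha\notin\cA$, then $\abs{z^\alpha}\leq a^{1/2}\sigma$.
\item Let $\alpha=\beta_1+\dots+\beta_r\in\cA$ with $r\geq3$ and $\abs{\beta_i}\in\cI\cup\{1\}$. Then no $[\beta_i]$ is radiating, and at most one $\beta_i$ is a threshold index.
\item The numbers $\lambda_\alpha$, $\alpha\in\cA_+$, are distinct.
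\end{enumerate}
\end{lem}

\begin{proof}
A non-radiating $\mu$ with $\abs{\mu}\in\cI$ satisfies $\abs{\mu}\leq m/\omega_1$. An element of $\cM$ has length three or exceeds such a $\mu$ by at most two units. Moreover, $\cM$ contains a multiple of each $e_j$. This gives (a). In the first case of (b) we have $[\alpha]\in\cM$. In the second case $[\alpha]$ strictly exceeds some $\mu\in\cM$, so $\abs{z^\alpha}\leq a\abs{z^\mu}$.

If $\beta<\alpha\in\cA$, then $[\beta]$ is not radiating, by the definition of $\cA$. If $\beta_1$ and $\beta_2$ were both threshold indices, we could choose $\beta_1<\beta<\alpha$ with $\abs{\beta}=\abs{\beta_1}+2$, and $[\beta]$ would be radiating. This proves (c).

If $\alpha\in\cA_+$ had the form $\beta+(e_j,e_j)$, then $[\beta]\cdot\omega>m$, so $[\beta]$ or $[\beta]+e_j$ would be radiating, which is impossible. Thus $\alpha\in\cA_+$ is determined by $\alpha^+-\alpha^-$, and (d) follows from Assumption~\ref{assump}(2).
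\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{Resolvent expansions and decay estimates}\label{sec-lin}

Let $\psi_0$ be the unique solution of $H\psi_0=0$ that tends to $1$ at infinity.

\begin{prop}\label{prop-res}
Let $F$ be a real Schwartz function. Then
\begin{equation}\label{JK}
\im\ip{F}{(H-k^2-i0)^{-1}F}=\frac{k}{4\pi}\ip{\psi_0}{F}^2+\cO(k^2)\quad\text{as } k\downarrow0 .
\end{equation}
The functions $v_\kappa=(H+\kappa^2)^{-1}F$ have a pointwise limit $v_0=:H^{-1}F$ as $\kappa\downarrow0$, and $Hv_0=F$. For all $j,J\geq0$ and small $\kappa\geq0$,
\begin{equation}\label{v-bounds}
\abs{\nabla^jv_\kappa}\lesssim\jap{x}^{-1}\jap{\kappa x}^{-J},\qquad
\abs{\nabla^j\partial_\kappa v_\kappa}\lesssim\jap{\kappa x}^{-J},\qquad
\abs{\nabla^jv_0}\lesssim\jap{x}^{-1-j}.
\end{equation}
\end{prop}

Let $\cL(g_1,g_2)=(g_2,-B^2g_1)$ be the generator of the linear flow, and put
\begin{equation*}
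\cJ\bF(t)=\int_0^te^{(t-s)\cL}P_c\bF(s)\,ds,\qquad \norm{v}_{\loc}=\norm{\jap{x}^{-3}v}_{H^1}.
\end{equation*}
Norms in time are taken over an interval $(0,T)$, and all constants are independent of $T$.

\begin{prop}\label{prop-disp}
For $j=0,1$ we have
\begin{gather}
\norm{e^{t\cL}P_c\bg}_{L^2_t\cX}\lesssim\norm{\bg}_{\cH},\qquad
\norm{\cJ\bF}_{L^2_t\cX_j}+\norm{\cJ\bF}_{L^\infty_t\cH}\lesssim\norm{\bF}_{L^2_t\cY_j},\label{str}\\
\norm{e^{t\cL}P_c\bg}_{\cX}\lesssim\jap{t}^{-1}\norm{\bg}_{\cY},\label{disp6}\\
\abs{\ip{g}{e^{itB}B^{-j}P_ch}}\lesssim\jap{t}^{-3/2}\norm{g}_{W^{4,1}}\norm{h}_{W^{4,1}}.\label{disp1}
\end{gather}
The first component $v$ of $e^{t\cL}P_c\bg+\cJ(0,F_1+F_2)$ satisfies
\begin{equation}\label{led}
\bigl\|\norm{v}_{\loc}\bigr\|_{L^2_t}\lesssim\norm{\bg}_{\cH}+\norm{\jap{x}^3F_1}_{L^2_tL^2}+\norm{F_2}_{L^1_tL^2}.
\end{equation}
\end{prop}

Both propositions follow from published results, as explained in Appendix~\ref{app}.

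For a continuous function $h\geq0$ on $[0,\infty)$ let
\begin{equation*}
Mh(t)=\sup_{0<\tau\leq t}\frac1\tau\int_{t-\tau}^th(s)\,ds .
\end{equation*}
Then $h\leq Mh$, and a dyadic decomposition gives, for $c>0$ and $0<\tau_0\leq t$,
\begin{equation}\label{max-tail}
\int_{\tau_0}^t\tau^{-1-c}h(t-\tau)\,d\tau\lesssim\tau_0^{-c}Mh(t).
\end{equation}
We shall also need weights in time. The argument is that of Stein \cite{St}.

\begin{lem}\label{lem-weight}
Let $w(t)=(1+t/T_0)^\theta$ with $0\leq\theta<\frac12$. Then, uniformly in $T_0>0$,
\begin{equation*}
\norm{w\cJ\bF}_{L^2_t\cX}\lesssim\norm{w\bF}_{L^2_t\cY},\qquad \norm{wMh}_{L^2_t}\lesssim\norm{wh}_{L^2_t}.
\end{equation*}
\end{lem}

\begin{proof}
For $\theta=0$ these are \eqref{str} and the Hardy--Littlewood theorem. Consider the integral operator with kernel $(w(t)/w(s)-1)/(t-s)$, $0<s<t$. Applied to $w\norm{\bF}_{\cY}$ it dominates $\norm{w\cJ\bF-\cJ(w\bF)}_{\cX}$, by \eqref{disp6}. Applied to $wh$ it dominates $wMh-M(wh)$. The kernel is homogeneous of degree $-1$ in $(T_0+t,T_0+s)$, and $\int_0^1(y^{-\theta}-1)(1-y)^{-1}y^{-1/2}dy<\infty$. Hence the operator is bounded on $L^2$ by the Schur test.
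\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{The nonlinear SLFG reduction}\label{sec-red}

We eliminate the non-radiating harmonics in favour of the amplitudes $z_j$. Consider
\begin{equation}\label{ansatz}
\widehat U=\sum_{j=1}^d(z_j+\bar z_j)\varphi_j+\sum_{\alpha\in\cA}z^\alpha u_\alpha,\qquad
\Omega_j(z)=\Bigl(\omega_j^2+\sum_{\gamma:\,(e_j+\gamma,\gamma)\in\cA}c_{j,\gamma}\abs{z^\gamma}^2\Bigr)^{1/2}.
\end{equation}
Let $D$ denote differentiation along the flow $\dot z_j=i\Omega_jz_j$. It annihilates functions of $\abs{z_1},\ldots,\abs{z_d}$, and
\begin{equation*}
Dz^\alpha=i\Lambda_\alpha z^\alpha,\qquad \Lambda_\alpha=(\alpha^+-\alpha^-)\cdot\Omega(z)=\lambda_\alpha+\cO(a^2).
\end{equation*}
For $\alpha\in\cA$ let $F_\alpha$ be the coefficient of $z^\alpha$ in the Taylor series of
\begin{equation}\label{F-def}
f(\widehat U)-\sum_{\beta\in\cA,\ \abs{\lambda_\beta}<m}(\Lambda_\beta^2-\lambda_\beta^2)z^\beta u_\beta .
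\end{equation}
It involves only those $u_\beta$ and $c_{j,\gamma}$ for which $\abs{\beta}<\abs{\alpha}$ and $2\abs{\gamma}+1<\abs{\alpha}$. We may therefore define the coefficients in \eqref{ansatz} by induction on $\abs{\alpha}$:
\begin{enumerate}[(i)]
\item If $\alpha=(e_j+\gamma,\gamma)$ or $\alpha=(\gamma,e_j+\gamma)$, then $c_{j,\gamma}=\ip{\varphi_j}{F_\alpha}$, and $u_\alpha\perp\varphi_j$ solves $(B^2-\omega_j^2)u_\alpha=c_{j,\gamma}\varphi_j-F_\alpha$.
\item For all other $\alpha$ with $\abs{\lambda_\alpha}<m$ we put $u_\alpha=-(B^2-\lambda_\alpha^2)^{-1}F_\alpha$. The inverse exists by Assumption~\ref{assump}(2).
\item If $\abs{\lambda_\alpha}=m$, then $u_\alpha=-H^{-1}F_\alpha$.
\item If $\abs{\lambda_\alpha}>m$, then $u_\alpha=-\sum_j(\omega_j^2-\lambda_\alpha^2)^{-1}\ip{\varphi_j}{F_\alpha}\varphi_j$.
\end{enumerate}
All these quantities are real and symmetric under the exchange of $\alpha^+$ and $\alpha^-$. If $F_\alpha$ is a Schwartz function, then so is $u_\alpha$, except in case (iii), where \eqref{v-bounds} applies. By Lemma~\ref{lem-ind}(c) each product occurring in $F_\alpha$ contains at most one factor of type (iii). Hence every $F_\alpha$ is a Schwartz function.

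At third order we find $c_{j,e_l}=3(2-\delta_{jl})f_3\int\varphi_j^2\varphi_l^2$, and these integrals are positive by unique continuation. For $\mu\in\N_0^d$ with $\mu\cdot\omega=m$ it follows that
\begin{equation}\label{shift}
k_\mu^2:=\Lambda_\mu^2-m^2=m\sum_{j,l}\frac{\mu_j}{\omega_j}c_{j,e_l}\abs{z_l}^2+\cO(a^4),\qquad\text{so that}\quad \frac{k_\mu^2}{f_3}\asymp a^2 .
\end{equation}
This is the shift of the threshold harmonic described in the introduction.

\begin{assumption}\label{fgr}
For every $\mu\in\cM$ the following number is positive:
\begin{equation*}
\Theta_\mu=\begin{cases}
\im\ip{F_\mu}{(B^2-\lambda_\mu^2-i0)^{-1}F_\mu},&\lambda_\mu>m,\\[4pt]
(4\pi)^{-1}\ip{\psi_0}{F_\mu}^2,&\lambda_\mu=m.
\end{cases}
\end{equation*}
\end{assumption}

\begin{rem}\label{rem-gen}
The first line is the usual Golden Rule constant. In both lines $\Theta_\mu$ is a non-negative quadratic form in $F_\mu$. Moreover, $F_\mu$ is a positive multiple of $f^{(\abs{\mu})}(0)\prod_j\varphi_j^{\mu_j}$ plus terms that depend on lower derivatives of $f$. If the form does not vanish on $\prod_j\varphi_j^{\mu_j}$, then $\Theta_\mu=0$ for at most one value of $f^{(\abs{\mu})}(0)$.
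\end{rem}

For $\alpha\in\cA_+$ we define the radiated power by evaluating the resolvent at the shifted frequency,
\begin{equation*}
\Pi_\alpha=2\Lambda_\alpha\abs{z^\alpha}^2\im\ip{F_\alpha}{(B^2-\Lambda_\alpha^2-i0)^{-1}F_\alpha}.
\end{equation*}
By \eqref{disp1} the last factor is H\"older continuous of order $\frac12$ in $\Lambda_\alpha$. Together with \eqref{JK} and \eqref{shift} this gives $0\leq\Pi_\alpha\lesssim\sigma_\alpha^2$ and, for $\mu\in\cM$,
\begin{equation}\label{power}
\Pi_\mu=\begin{cases}
2\lambda_\mu\abs{z^\mu}^2\bigl(\Theta_\mu+\cO(a)\bigr),&\lambda_\mu>m,\\[4pt]
2mk_\mu\abs{z^\mu}^2\bigl(\Theta_\mu+\cO(a)\bigr),&\lambda_\mu=m.
\end{cases}
\end{equation}
Thus $\sum_{\alpha\in\cA_+}\Pi_\alpha\asymp\sigma^2$ for small $a$ under Assumption~\ref{fgr}.

The function $\widehat U$ has infinite energy in general. The next lemma corrects this.

\begin{lem}\label{lem-prof}
For small $z$ there is a real function $U(z)$ with the following properties, valid for every $j\geq0$.
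\begin{enumerate}[\upshape(a)]
\item The map $z\mapsto\bU=(U,DU)\in\cY_j$ is $C^1$, and
\begin{equation*}
\Bigl\|\bU-\sum_l\bigl(2\re z_l,-2\omega_l\im z_l\bigr)\varphi_l\Bigr\|_{H^2\times L^2}\lesssim a^{5/2},\qquad
\norm{\jap{x}^3U}_{W^{1,6}}\lesssim a^{1/2}.
\end{equation*}
\item The residual $S=D^2U+B^2U+f(U)$ can be written as $S=S_0+S_1$, where
\begin{equation*}
S_0=\sum_{\alpha\in\cA_+}2\re(z^\alpha)G_\alpha,\qquad \norm{S_1}_{W^{j,6/5}}\lesssim a^{1/2}\sigma .
\end{equation*}
\item The functions $G_\alpha=P_cG_\alpha$ are real, depend on $z$ only through $\abs{z_1},\ldots,\abs{z_d}$, and satisfy
\begin{gather}
\norm{G_\alpha}_{W^{j,q}}+a\norm{\nabla_zG_\alpha}_{W^{j,q}}\lesssim b_\alpha^{3-3/q},\qquad1\leq q\leq2,\label{G-bound}\\
2\Lambda_\alpha\abs{z^\alpha}^2\im\ip{G_\alpha}{(B^2-\Lambda_\alpha^2-i0)^{-1}G_\alpha}=\Pi_\alpha .\label{G-power}
\end{gather}
If $\lambda_\alpha>m$, then $G_\alpha=P_cF_\alpha$. If $\lambda_\alpha=m$, then $\ip{G_\alpha}{HG_\alpha}\lesssim a^4$.
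\end{enumerate}
\end{lem}

In particular $\norm{S_0}_{W^{j,6/5}}\lesssim\sigma$.

\begin{proof}
Call a family $h(z,x)$, defined for small $z\neq0$, a \emph{tail} if it depends on $z$ only through $\abs{z_1},\ldots,\abs{z_d}$ and
\begin{equation*}
\abs{\nabla_x^jh}+a\abs{\nabla_x^j\nabla_zh}\lesssim\jap{x}^{-1}\jap{ax}^{-4}\quad\text{for all } j.
\end{equation*}
The right-hand side has $L^q$ norm $\cO(a^{1-3/q})$ for $1\leq q\leq2$, and its product with $\jap{x}^3$ has $L^6$ norm $\cO(a^{-5/2})$. We obtain $U$ from $\widehat U$ by replacing $u_\alpha$ by a tail $U_\alpha$ for each threshold index $\alpha\in\cA$. Since $\abs{\alpha}\geq3$, statement (a) is then immediate. Put
\begin{equation*}
\widetilde G_\alpha=(B^2-\Lambda_\alpha^2)U_\alpha+F_\alpha .
\end{equation*}

Suppose first that $[\alpha]$ is not radiating. Then $[\alpha]\cdot\omega=m$, so one of $\alpha^\pm$ is zero, and $f_3<0$. By \eqref{shift} the number $\kappa=(m^2-\Lambda_\alpha^2)^{1/2}$ satisfies $\kappa\asymp a$ and $\abs{\nabla_z\kappa}\lesssim1$. We take $U_\alpha=-(H+\kappa^2)^{-1}F_\alpha$. By \eqref{v-bounds} this is a tail, and
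\begin{equation}\label{closed}
\widetilde G_\alpha=0,\qquad\norm{U_\alpha-u_\alpha}_{W^{j,\infty}}\lesssim a .
\end{equation}

Suppose next that $[\alpha]\in\cM$. Fix a real $\chi\in C_0^\infty(\R^3)$ equal to one near the origin, and take $U_\alpha=\chi_au_\alpha$, where $\chi_a(x)=\chi(ax)$. Then
\begin{equation*}
\widetilde G_\alpha=(1-\chi_a)F_\alpha-2\nabla\chi_a\cdot\nabla u_\alpha-(\Delta\chi_a)u_\alpha-(\Lambda_\alpha^2-m^2)\chi_au_\alpha .
\end{equation*}
The last bound in \eqref{v-bounds} shows that $U_\alpha$ and $a^{-2}\widetilde G_\alpha$ are tails, and that $\norm{\nabla\widetilde G_\alpha}_2\lesssim a^2$. If $[\alpha]\cdot\omega>m$, then $\norm{z^\alpha\widetilde G_\alpha}_{W^{j,6/5}}\lesssim a^{1/2}\sigma$ by Lemma~\ref{lem-ind}(b), and this term goes into $S_1$. Otherwise $\alpha$ or its conjugate belongs to $\cM$, and we put $G_\alpha=P_c\widetilde G_\alpha$. The term $z^\alpha(1-P_c)\widetilde G_\alpha$ is $\cO(a^{3/2}\sigma)$ and goes into $S_1$.

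The bounds in (c) are now clear. For the threshold index $U_\alpha$ is real and compactly supported. Hence the expectations of $(B^2-\Lambda_\alpha^2-i0)^{-1}$ in $\widetilde G_\alpha$ and in $F_\alpha$ differ by a real number. The discrete components also contribute only real numbers. This proves \eqref{G-power}.

It remains to estimate the other terms of $S$. Expand $f$, and also $\Lambda_\beta^2$ for $\abs{\lambda_\beta}<m$, by Taylor's formula up to order $L$. As $\abs{\nabla^jU}\lesssim a\jap{x}^{-1}$, the remainders are $\cO(a^{L+1})=\cO(a^{1/2}\sigma)$ in $W^{j,6/5}$. Each term of the expansions is a monomial $z^\alpha$, $\abs{\alpha}\in\cI$, times a function which is $\cO(\jap{x}^{-3})$ with all its derivatives, and so is bounded in $W^{j,6/5}$. The terms with $\alpha\notin\cA$ are $\cO(a^{1/2}\sigma)$ by Lemma~\ref{lem-ind}(b).

A term with $\alpha\in\cA$ agrees with the corresponding term of \eqref{F-def} unless it contains a factor $U_\beta$ with a threshold index $\beta$. In that case Lemma~\ref{lem-ind}(c) shows that \eqref{closed} applies to $\beta$ and that the other factors are Schwartz functions. Since then $[\alpha]\cdot\omega>m$, the difference is $\cO(a\sigma)$.

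Finally, the contributions of $F_\alpha$ with $\abs{\lambda_\alpha}<m$ are cancelled by (i) and (ii). For $\abs{\lambda_\alpha}>m$ rule (iv) leaves $z^\alpha P_cF_\alpha+\cO(a^2\sigma)$. This proves (b).
\end{proof}

From now on $\bu$ is a solution of \eqref{nlkg} with $\norm{\bu(0)}_{\cH}\lesssim\eps$, and $\eps>0$ is small. By Lemma~\ref{lem-prof}(a) and the inverse function theorem there is a $C^1$ function $z(t)$ such that
\begin{equation*}
\bu=\bU(z)+\bxi,\qquad \bxi=(\xi_1,\xi_2)=P_c\bxi,\qquad a+\norm{\bxi}_{\cH}\lesssim\eps .
\end{equation*}
Let $\rho_j=\dot z_j-i\Omega_jz_j$ and $g=f(U+\xi_1)-f(U)$. A prime on a function of $z$ denotes its real differential. Equation \eqref{nlkg} becomes
\begin{equation}\label{xi-eq}
\dot\bxi=\cL\bxi-(0,S+g)-\bU'\rho .
\end{equation}
Accordingly $\bxi=\bxi^0+\sum_{\alpha\in\cA_+}\bxi^\alpha+\bxi^R$, where
\begin{equation*}
\bxi^0=e^{t\cL}\bxi(0),\quad \bxi^\alpha=-\cJ\bigl(0,2\re(z^\alpha)G_\alpha\bigr),\quad
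\bxi^R=-\cJ\bR,\quad \bR=(0,S_1+g)+\bU'\rho .
\end{equation*}
We introduce
\begin{gather*}
\delta(t)=a+\norm{\xi_1}_6\lesssim\eps,\\
N(t)=\sigma+\eps\jap{t}^{-1}+\norm{\bxi^0}_{\cX}+\sum_{\alpha\in\cA_+}\norm{\bxi^\alpha}_{\cX}+\norm{\bxi^R}_{\cX},
\end{gather*}
and the linear functionals
\begin{equation*}
W_\alpha(\bxi)=\re(z^\alpha)\ip{G_\alpha}{\xi_2}+\Lambda_\alpha\im(z^\alpha)\ip{G_\alpha}{\xi_1},\qquad\alpha\in\cA_+ .
\end{equation*}
By \eqref{G-bound} their norms on $\cX$ are $\cO(\sigma_\alpha)$.

\begin{lem}\label{lem-mod}
We have
\begin{gather}
\abs{\rho}\lesssim\delta^{1/2}N,\qquad \norm{\bR}_{\cY}\lesssim\delta^{1/2}N+a^{3/2}\norm{\xi_1}_{\loc},\label{R-bound}\\
\bigl\|\norm{\xi_1}_{\loc}\bigr\|_{L^2_t}\lesssim\eps+\norm{N}_{L^2_t}+\eps\norm{N}_{L^2_t}^2 .\label{loc-bound}
\end{gather}
\end{lem}

\begin{lem}\label{lem-en}
There is a $C^1$ function $\cE(t)=2\sum_j\omega_j^2\abs{z_j}^2+\cO(a^{5/2})$ such that
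\begin{equation*}
\dot\cE=\sum_{\alpha\in\cA_+}W_\alpha(\bxi)+\cO(\delta^{1/2}N^2).
\end{equation*}
\end{lem}

\begin{proof}[\bf Proof of Lemma~\ref{lem-mod}]
Assumption~\ref{assump}(3) gives $\abs{f''(u)}\lesssim\abs{u}$, and therefore
\begin{equation*}
\abs{g}\lesssim(U^2+\xi_1^2)\abs{\xi_1},\qquad
\abs{\nabla g}\lesssim(U^2+\xi_1^2)\abs{\nabla\xi_1}+(\abs{U}+\abs{\xi_1})\abs{\xi_1}\abs{\nabla U}.
\end{equation*}
Apply $1-P_c$ to \eqref{xi-eq}. Since $(1-P_c)\bU'$ is invertible and $S_0=P_cS_0$, we get $\abs{\rho}\lesssim\norm{S_1}_{6/5}+\norm{g}_2\lesssim\delta^{1/2}N$. Next, H\"older's inequality yields
\begin{align*}
\norm{g}_{W^{1,6/5}}&\lesssim\bigl(\norm{\xi_1}_{H^1}+\norm{U}_{H^1}\bigr)\norm{\xi_1}_6^2+\norm{U}_6\norm{\jap{x}^3U}_{W^{1,6}}\norm{\xi_1}_{\loc}\\
&\lesssim\eps\delta N+a^{3/2}\norm{\xi_1}_{\loc},
\end{align*}
which completes \eqref{R-bound}.

For \eqref{loc-bound} write $g=g_1+f(\xi_1)$. Then $\abs{g_1}\lesssim\abs{U}\abs{\xi_1}(\abs{U}+\abs{\xi_1})$, so $\norm{\jap{x}^3g_1}_2\lesssim N$, while $\norm{f(\xi_1)}_2\lesssim\eps N^2$. These two sources and the initial data are estimated by \eqref{led}. The remaining source $(0,S)+\bU'\rho$ in \eqref{xi-eq} is $\cO(N)$ in $\cY_1$. For it we use \eqref{str} with $j=1$ and $\norm{v}_{\loc}\lesssim\norm{v}_{W^{1,6}}$.
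\end{proof}

\begin{proof}[\bf Proof of Lemma~\ref{lem-en}]
Put $Y=B^2U+f(U)=S-D^2U$ and
\begin{equation*}
\cE_0=E(\bU)+\ip{Y}{\xi_1}+\ip{DU}{\xi_2},\qquad \cE=\cE_0-\tfrac12\ip{S_0}{\xi_1}.
\end{equation*}
The expansion of $\cE$ follows from Lemma~\ref{lem-prof} and $\bxi=P_c\bxi$. As $\cE_0=E(\bU)+dE(\bU)[\bu-\bU]$, the terms $dE(\bU)[\dot\bU]$ cancel on differentiation, and
\begin{equation*}
\dot\cE_0=\ip{DY+Y'\rho}{\xi_1}+\ip{D^2U+(DU)'\rho}{\xi_2}+\ip{Y}{DU+\xi_2}-\ip{DU}{Y+B^2\xi_1+g}.
\end{equation*}
Since $DY=(B^2+f'(U))DU$, this simplifies to
\begin{equation*}
\dot\cE_0=\ip{S}{\xi_2}+\ip{Y'\rho}{\xi_1}+\ip{(DU)'\rho}{\xi_2}-\ip{DU}{g-f'(U)\xi_1}.
\end{equation*}
The second and third terms are $\cO(\abs{\rho}N)$, because $\bU'$ is bounded in $\cY$. The last term is $\cO(\norm{DU}_2\,\delta N^2)$, and $\ip{S_1}{\xi_2}=\cO(a^{1/2}N^2)$. Finally, \eqref{xi-eq} and \eqref{G-bound} give
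\begin{equation*}
\frac{d}{dt}\ip{S_0}{\xi_1}=\ip{DS_0}{\xi_1}+\ip{S_0}{\xi_2}+\cO(\abs{\rho}N),
\end{equation*}
and $\frac12\bigl(\ip{S_0}{\xi_2}-\ip{DS_0}{\xi_1}\bigr)=\sum_\alpha W_\alpha(\bxi)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}\label{sec-main}

Lemma~\ref{lem-en} reduces the problem to the quantities $W_\alpha(\bxi^\beta)$, which depend only on the history of $z$. The diagonal ones give the modified Golden Rule.

\begin{lem}\label{lem-diag}
For $\alpha\in\cA_+$ and $t>0$ we have $\abs{W_\alpha(\bxi^\alpha)+\Pi_\alpha}\lesssim a^{1/20}(MN)^2$.
\end{lem}

\begin{proof}
Fix $t$. Quantities without an argument are evaluated at $t$. We write $\zeta=z^\alpha$ and drop the index $\alpha$ from $b$, $G$ and $\Lambda$. We may assume $a>0$, and we put $K=a^{-1/10}$. If $MN>K\sigma_\alpha$, then $\abs{W_\alpha(\bxi^\alpha)}+\Pi_\alpha\lesssim\sigma_\alpha N\leq K^{-1}(MN)^2$, and we are done. Assume therefore that
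\begin{equation}\label{good}
MN\leq K\sigma_\alpha\leq Ka^3b^{1/2}.
\end{equation}

\emph{The frozen source.} We have
\begin{equation}\label{duh}
\bxi^\alpha(t)=-2\int_0^t\re\zeta(t-\tau)\,\bigl(B^{-1}\sin\tau B,\ \cos\tau B\bigr)G(t-\tau)\,d\tau .
\end{equation}
Replace here $\zeta(t-\tau)$ by $\zeta e^{-i\Lambda\tau}$, the function $G(t-\tau)$ by $G$, and the upper limit by $\infty$. Let $r=\ip{G}{(B^2-\Lambda^2-i0)^{-1}G}$. Then
\begin{equation*}
\int_0^\infty e^{-i\Lambda\tau}\ip{G}{B^{-1}\sin(\tau B)G}\,d\tau=\bar r,\qquad
\int_0^\infty e^{-i\Lambda\tau}\ip{G}{\cos(\tau B)G}\,d\tau=i\Lambda\bar r ,
\end{equation*}
the integrals being absolutely convergent by \eqref{disp1}. By \eqref{G-power} the replacement turns $W_\alpha(\bxi^\alpha)$ into
\begin{equation*}
2\Lambda\bigl(\re\zeta\,\im(\zeta\bar r)-\im\zeta\,\re(\zeta\bar r)\bigr)=-2\Lambda\abs{\zeta}^2\im r=-\Pi_\alpha .
\end{equation*}
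We estimate the error separately for $\tau\leq\tau_0$ and $\tau>\tau_0$, where $\tau_0=Kb^{-2}$. From $\eps\jap{t}^{-1}\leq N$, $a\lesssim\eps$ and \eqref{good} we get $\jap{t}/\tau_0\gtrsim K^{-2}a^{-2}b^{3/2}\geq a^{-3/10}$. Hence $\tau_0<t$.

\emph{The region $\tau\leq\tau_0$.} By \eqref{R-bound} and \eqref{good},
\begin{equation*}
\eta:=\int_{t-\tau_0}^t\abs{\rho(s)}\,ds\lesssim\tau_0MN\leq K^2b^{-3/2}\abs{\zeta}\leq K^2a^{3/2}.
\end{equation*}
On $[t-\tau_0,t]$ each $\abs{z_j(s)}$ differs from $\abs{z_j}$ by at most $\eta$. Consequently $a(s)\asymp a$, $\Lambda(s)=\Lambda+\cO(a\eta)$, and \eqref{G-bound} gives
\begin{equation*}
\norm{G(s)-G}_2\lesssim K^2a^{1/2}b^{3/2}.
\end{equation*}
Moreover, $\dot\zeta(s)=i\Lambda(s)\zeta(s)+\cO(a^2\abs{\rho(s)})$ and $a^2\eta\lesssim K^2a^{1/2}\abs{\zeta}$. It follows that $\abs{\zeta(s)}\lesssim\abs{\zeta}$ and
\begin{equation*}
\abs{\zeta(t-\tau)-\zeta e^{-i\Lambda\tau}}\lesssim a^2\eta+a\eta\tau_0\abs{\zeta}\lesssim K^3a^{1/2}\abs{\zeta}.
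\end{equation*}
Since $\norm{G}_2\lesssim b^{3/2}$, the error from this region is at most
\begin{equation*}
C\tau_0K^3a^{1/2}b^3\abs{\zeta}^2=CK^4a^{1/2}\sigma_\alpha^2=Ca^{1/10}\sigma_\alpha^2 .
\end{equation*}

\emph{The region $\tau>\tau_0$.} We use \eqref{disp1} and $\norm{G(s)}_{W^{4,1}}\lesssim1$. The frozen integral contributes $\cO(\abs{\zeta}^2\tau_0^{-1/2})=\cO(K^{-1/2}\sigma_\alpha^2)$. The true one contributes at most
\begin{equation}\label{far}
C\abs{\zeta}\int_{\tau_0}^t\tau^{-3/2}\abs{\zeta(t-\tau)}\,d\tau .
\end{equation}
Let $s=t-\tau$. Where $b(s)\geq b/2$ we have $\abs{\zeta}\abs{\zeta(s)}\lesssim b^{-1}\sigma_\alpha N(s)$. By \eqref{max-tail} this part of \eqref{far} is $\cO(K^{-1/2}\sigma_\alpha MN)$.

The inequality $b(s)<b/2$ can occur only for the threshold index, for which $b=a$. It implies $a/2\leq\int_s^t\abs{\rho}\lesssim\tau MN$, so that $\tau\gtrsim a/MN$. Furthermore, $\abs{\zeta(s)}\leq a(s)^3$ gives $\abs{\zeta(s)}\leq\sigma_\alpha(s)^{6/7}$. By \eqref{max-tail} and Jensen's inequality this part of \eqref{far} is bounded by
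\begin{equation*}
Ca^{-1/2}\sigma_\alpha\,(MN/a)^{1/2}(MN)^{6/7}\leq Ca^{-1}(MN)^{5/14}(MN)^2\leq Ca^{3/14}(MN)^2,
\end{equation*}
because \eqref{good} now reads $MN\leq a^{17/5}$. The lemma follows, as $K^{-1/2}=a^{1/20}$.
\end{proof}

\begin{lem}\label{lem-off}
For $\alpha\neq\beta$ in $\cA_+$ there is a $C^1$ function $\cE_{\alpha\beta}(t)=\cO(\sigma^2)$ such that
\begin{equation*}
W_\alpha(\bxi^\beta)=\dot\cE_{\alpha\beta}+\cO\bigl(\eps^{1/10}(MN)^2\bigr).
\end{equation*}
\end{lem}

\begin{proof}
By Lemma~\ref{lem-ind}(d) we have $\lambda_\alpha\neq\lambda_\beta$. Suppose first that one of the two indices is the threshold index. Denote it by $\mu$ and the other one by $\gamma$. On the range of $P_c$ we have $H\geq0$, and $\norm{H^{-1/2}G_\gamma}_2<\infty$ by Proposition~\ref{prop-res}. Since $\norm{H^{1/2}G_\mu}_2\lesssim a^2$, estimate \eqref{disp1} gives, for $j=0,1$,
\begin{equation*}
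\abs{\ip{G_\mu}{e^{\pm i\tau B}B^{-j}G_\gamma}}\lesssim\min\{a^2,\jap{\tau}^{-3/2}\}\leq a^{3/5}\jap{\tau}^{-21/20}.
\end{equation*}
Here $a$ is taken at the same time as $G_\mu$, and $a^{3/5}\abs{z^\mu}\lesssim\eps^{1/10}\sigma$. By \eqref{duh} and \eqref{max-tail} the claim holds with $\cE_{\alpha\beta}=0$.

Suppose now that $\lambda_\alpha,\lambda_\beta>m$, so that $G_\alpha$ and $G_\beta$ do not depend on $z$. We have
\begin{equation}\label{mono}
\tfrac{d}{dt}z^\beta=i\lambda_\beta z^\beta+\cO(\eps^2N),
\end{equation}
and likewise for $\alpha$. For $\tau\leq t$ it follows that
\begin{equation*}
\abs{z^\beta(t-\tau)-e^{-i\lambda_\beta\tau}z^\beta(t)}\lesssim\min\{\eps^2\tau MN(t),\ N(t-\tau)+N(t)\}.
\end{equation*}
Freeze the source in the formula \eqref{duh} for $\bxi^\beta$, use \eqref{disp1}, and split the integral at $\tau=\eps^{-2}$. The resulting error in $W_\alpha(\bxi^\beta)$ is $\cO(\eps(MN)^2)$. Extending the frozen integral to $\infty$ costs $\cO(\sigma^2\jap{t}^{-1/2})$, which is $\cO(\eps N^2)$ because $\sigma\jap{t}^{-1}\lesssim\eps^2N$. After replacing $\Lambda_\alpha$ by $\lambda_\alpha$ we obtain
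\begin{equation*}
W_\alpha(\bxi^\beta)=\re\bigl(c_+z^\alpha z^\beta+c_-z^\alpha\overline{z^\beta}\bigr)+\cO\bigl(\eps(MN)^2\bigr)
\end{equation*}
with constants $c_\pm$. By \eqref{mono} we can take
\begin{equation*}
\cE_{\alpha\beta}=\im\Bigl(\frac{c_+z^\alpha z^\beta}{\lambda_\alpha+\lambda_\beta}+\frac{c_-z^\alpha\overline{z^\beta}}{\lambda_\alpha-\lambda_\beta}\Bigr).\qedhere
\end{equation*}
\end{proof}

Our first theorem concerns data in the energy space.

\begin{thm}\label{main1}
Let Assumptions~\ref{assump} and~\ref{fgr} be satisfied. If $\norm{\bu(0)}_{\cH}$ is sufficiently small, then there is $\bxi_+\in P_c\cH$ such that the solution of \eqref{nlkg} obeys
\begin{equation*}
\lim_{t\to\infty}\norm{\bu(t)-e^{t\cL}\bxi_+}_{\cH}=0 .
\end{equation*}
In particular, $\norm{u(t)}_6\to0$ and all bound state components of $\bu(t)$ tend to zero.
\end{thm}

\begin{proof}
Let $T$ be such that $\norm{N}_{L^2_t}\leq1$ on $(0,T)$. By \eqref{str} and Lemma~\ref{lem-mod},
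\begin{equation*}
\norm{\bxi^0}_{L^2_t\cX}\lesssim\eps,\qquad\norm{\bxi^\alpha}_{L^2_t\cX}\lesssim\norm{\sigma}_{L^2_t},\qquad
\norm{\bxi^R}_{L^2_t\cX}\lesssim\eps^{1/2}\bigl(\eps+\norm{N}_{L^2_t}\bigr).
\end{equation*}
Hence $\norm{N}_{L^2_t}\lesssim\eps+\norm{\sigma}_{L^2_t}$. Integrate the identity of Lemma~\ref{lem-en}, using Lemmata~\ref{lem-diag} and~\ref{lem-off}. Since $\sum_\alpha\Pi_\alpha\asymp\sigma^2$, this gives
\begin{equation*}
\norm{\sigma}_{L^2_t}^2\lesssim\eps^2+\eps\norm{\sigma}_{L^2_t}+\eps^{1/20}\bigl(\eps+\norm{\sigma}_{L^2_t}\bigr)^2 .
\end{equation*}
Thus $\norm{N}_{L^2_t}\lesssim\eps$. By continuity in $T$ and \eqref{loc-bound},
\begin{equation}\label{global}
\norm{N}_{L^2(0,\infty)}+\bigl\|\norm{\xi_1}_{\loc}\bigr\|_{L^2(0,\infty)}\lesssim\eps .
\end{equation}
Now $a^{L+1/2}$ is square integrable and $\dot z$ is bounded, so $a(t)\to0$. The source in \eqref{xi-eq} belongs to $L^2((0,\infty);\cY)$. By \eqref{str} the limit $\bxi_+=\lim_{t\to\infty}e^{-t\cL}\bxi(t)$ therefore exists in $\cH$. Finally, $e^{t\cL}\bxi_+\to0$ in $\cX$ by \eqref{disp6} and density. In particular $\delta(t)\to0$.
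\end{proof}

Let now $d=1$ and $\varphi=\varphi_1$. Then $\cA_+=\cM=\{p\}$, where $p$ is the least element of $\cI$ such that $p\omega>m$, or $p\omega=m$ and $f_3>0$. Define
\begin{equation}\label{Gamma}
\begin{aligned}
\nu&=2p-1,&\Gamma&=\frac{p^2\sqrt{3f_3}}{8\pi\omega}\,\norm{\varphi}_4^2\,\ip{\psi_0}{F_p}^2&&\text{if } p\omega=m,\\[4pt]
\nu&=2p-2,\quad&\Gamma&=\frac{p}{2\omega}\im\ip{F_p}{(B^2-p^2\omega^2-i0)^{-1}F_p}\quad&&\text{if } p\omega>m .
\end{aligned}
\end{equation}
Assumption~\ref{fgr} says that $\Gamma>0$. In both cases $\nu\geq4$, and \eqref{shift} and \eqref{power} give
\begin{equation}\label{power1}
\sigma^2=a^{\nu+2},\qquad\Pi_p=4\omega^2\Gamma a^{\nu+2}+\cO(a^{\nu+3}).
\end{equation}

\begin{thm}\label{main2}
Let Assumption~\ref{assump} be satisfied with $d=1$, let $\Gamma>0$, and fix $c_0>0$. If $\eps>0$ is sufficiently small, $\norm{\bu(0)}_{\cY}\leq\eps$ and $A(0)\geq c_0\eps$, then the amplitude \eqref{A-def} satisfies
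\begin{equation*}
\sup_{t\geq0}\Bigl|A(t)\bigl(A(0)^{-\nu}+\nu\Gamma t\bigr)^{1/\nu}-1\Bigr|\leq C\eps^{1/20},\qquad
\lim_{t\to\infty}t^{1/\nu}A(t)=(\nu\Gamma)^{-1/\nu}.
\end{equation*}
\end{thm}

\begin{proof}
Put $y=\cE/(2\omega^2)$. Both $y$ and $A^2$ equal $a^2(1+\cO(a^{1/2}))$, and $a(t)\to0$, so it suffices to study $y$. Lemmata~\ref{lem-en} and~\ref{lem-diag} together with \eqref{power1} show that
\begin{equation}\label{ode}
\dot y=-2\Gamma y^{1+\nu/2}+e,\qquad
\abs{e}\lesssim\sigma\bigl(\norm{\bxi^0}_{\cX}+\norm{\bxi^R}_{\cX}\bigr)+\delta^{1/20}(MN)^2 .
\end{equation}
By \eqref{disp6} we now have $\norm{\bxi^0}_{\cX}\lesssim\eps\jap{t}^{-1}$. Let $T_0=\eps^{-\nu}$ and
\begin{gather*}
w(t)=(1+t/T_0)^{3/(2\nu)},\qquad Z(t)=\eps(1+t/T_0)^{1/(2\nu)},\\
X(T)=\sup_{0\leq t\leq T}wa+\norm{w\sigma}_{L^2(0,T)}.
\end{gather*}
Lemma~\ref{lem-weight} applies to $w$, since $\nu\geq4$. Together with \eqref{R-bound} and \eqref{global} it gives
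\begin{equation}\label{wR}
\norm{w\bxi^R}_{L^2_t\cX}\lesssim\norm{w\delta^{1/2}N}_{L^2_t}+\eps\sup_{0\leq t\leq T}wa^{3/2},
\end{equation}
and consequently
\begin{equation*}
\norm{wMN}_{L^2_t}\lesssim\norm{wN}_{L^2_t}\lesssim\eps+X,\qquad \norm{w\bxi^R}_{L^2_t\cX}\lesssim\eps^{1/2}(\eps+X).
\end{equation*}
Multiply \eqref{ode} by $w^2$ and integrate. By Young's inequality,
\begin{equation*}
2w\dot wy\leq\Gamma w^2y^{1+\nu/2}+Cw^2(T_0+t)^{-1-2/\nu},
\end{equation*}
and the integral of the last term over $(0,T)$ is $\cO(Z(T)^2)$. We arrive at
\begin{equation*}
X^2\lesssim Z^2+\eps X+\eps^{1/20}(\eps+X)^2 .
\end{equation*}
Hence $X\lesssim Z$, and in particular $a\lesssim\eps(1+t/T_0)^{-1/\nu}$.

We insert these bounds into the estimate of $e$. As $w^2\sigma\lesssim\eps^3$, the term with $\bxi^0$ contributes $\cO(\eps^4\log(2+T))$ to $\int_0^Tw^2\abs{e}\,dt$. The last term of \eqref{wR} is $\cO(\eps^{5/2})$. The remaining terms carry a power of $\delta$, which is $\cO(\eps)$ and tends to zero as $t\to\infty$. Since $Z(T)$ grows like a power of $T$, we conclude that
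\begin{equation}\label{e-small}
\int_0^Tw^2\abs{e}\,dt\leq h(T)Z(T)^2,\qquad h(T)\lesssim\eps^{1/20},\qquad\lim_{T\to\infty}h(T)=0 .
\end{equation}

Let $y_*(t)=(y(0)^{-\nu/2}+\nu\Gamma t)^{-2/\nu}$, which solves \eqref{ode} with $e=0$. As $y(0)\asymp\eps^2$, we have $y_*\asymp Z^2/w^2$ and $y_*^{-3/2}\asymp\eps^{-3}w^2$. As long as $y\geq y_*/2$, convexity shows that the difference quotient of $s\mapsto s^{1+\nu/2}$ between $y$ and $y_*$ is at least $\frac32y_*^{\nu/2}$. Therefore
\begin{equation*}
\frac{d}{dt}\bigl(y_*^{-3/2}\abs{y-y_*}\bigr)\leq y_*^{-3/2}\abs{e}
\end{equation*}
almost everywhere, and \eqref{e-small} yields $\abs{y(T)-y_*(T)}\lesssim h(T)y_*(T)$. By continuity the inequality $y\geq y_*/2$ persists for all times, and both assertions follow.
\end{proof}

\begin{rem}
For $f(u)=\pm u^3$ and $n\omega=m$ with $n$ odd we have $p=n$ in the defocusing case and $p=n+2$ in the focusing case. This is \eqref{nu-intro}. In the focusing case the threshold harmonic does not radiate, but it still enters $\Gamma$. For $n=3$, for instance, $\nu=8$ and $F_5=-3\varphi^2H^{-1}\varphi^3$.
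\end{rem}

At the threshold the Golden Rule constant involves $\psi_0$ in place of an oscillating wave. This makes it possible to prove that it is positive.

\begin{cor}\label{cor-well}
Let $V$ satisfy Assumption~\ref{assump}\textup{(1)} and be a non-decreasing function of $\abs{x}$. Suppose that $H$ has exactly one negative eigenvalue, and that it equals $-\frac89m^2$, so that $3\omega=m$. Let $f(u)=u^3$. Then all solutions with small data in $\cH$ scatter, and for data as in Theorem~\ref{main2}
\begin{equation*}
\lim_{t\to\infty}t^{1/5}A(t)=\Bigl(\frac{45\sqrt3}{8\pi\omega}\,\norm{\varphi}_4^2\,\ip{\psi_0}{\varphi^3}^2\Bigr)^{-1/5}\in(0,\infty).
\end{equation*}
\end{cor}

\begin{proof}
Here $p=3$ and $F_3=\varphi^3$, so we only have to show that $\ip{\psi_0}{\varphi^3}\neq0$. The ground state $\varphi$ may be taken positive, and by rearrangement it is radial and non-increasing. The function $\psi_0$ is radial, and by Sturm's oscillation theorem it has exactly one zero $r_0>0$. Thus $\psi_0<0$ for $\abs{x}<r_0$ and $\psi_0>0$ for $\abs{x}>r_0$. Since $H\psi_0=0$, we have $\ip{\psi_0}{\varphi}=0$. Hence, for every $n\geq2$,
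\begin{equation}\label{sign}
\ip{\psi_0}{\varphi^n}=\int_{\R^3}\psi_0\,\varphi\,\bigl(\varphi^{n-1}-\varphi(r_0)^{n-1}\bigr)\,dx<0,
\end{equation}
because the integrand is non-positive, and negative for large $\abs{x}$.
\end{proof}

\begin{rem}
An example is $V(x)=-ce^{-\abs{x}^2}$ with $c$ slightly above the value at which the first bound state appears, and with $m$ chosen accordingly. By \eqref{sign} and Remark~\ref{rem-gen}, for such wells, $f_3>0$ and $n\omega=m$ with $n\in\cI$, the law $t^{-1/(2n-1)}$ holds for all but at most one value of $f^{(n)}(0)$. Our method does not cover multiple eigenvalues, the case $f_3=0$, or a zero-energy resonance of $H$.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Comments on Propositions~\ref{prop-res} and~\ref{prop-disp}}\label{app}

Let $R_0(\kappa)$ be convolution with $e^{-\kappa\abs{x}}/(4\pi\abs{x})$. Assumption~\ref{assump}(1) means that $1+VR_0(0)$ is invertible on $\jap{x}^{-3}L^2$, and $\psi_0=(1+R_0(0)V)^{-1}1$. In this regular case Jensen and Kato \cite[Section~6]{JK} proved that
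\begin{equation*}
(H-k^2-i0)^{-1}=R_0(0)\bigl(1+VR_0(0)\bigr)^{-1}+\frac{ik}{4\pi}\ip{\psi_0}{\cdot\,}\psi_0+\cO(k^2)
\end{equation*}
as operators from $\jap{x}^{-s}L^2$ to $\jap{x}^sL^2$ for large $s$. This gives \eqref{JK}.

To obtain \eqref{v-bounds}, write $v_\kappa=R_0(\kappa)h_\kappa$ with $h_\kappa=(1+VR_0(\kappa))^{-1}F$. For small $\kappa\geq0$ the function $h_\kappa$ is $C^1$ in $\kappa$ with values in $\jap{x}^{-3}L^2$. Iteration of $h_\kappa=F-VR_0(\kappa)h_\kappa$ shows that $h_\kappa$ and $\partial_\kappa h_\kappa$ are bounded in the Schwartz space. The kernels of $R_0(\kappa)$ and $\partial_\kappa R_0(\kappa)$ are $\cO(\abs{x}^{-1}\jap{\kappa x}^{-J})$ and $\cO(\jap{\kappa x}^{-J})$ respectively, which gives the first two bounds. The third one holds for the Newton potential of any Schwartz function.

We turn to Proposition~\ref{prop-disp}. For $B_0=(-\Delta+m^2)^{1/2}$ one has the dispersive estimates
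\begin{equation*}
\norm{e^{itB_0}g}_6\lesssim\abs{t}^{-1}\norm{g}_{W^{5/3,6/5}},\qquad
\norm{e^{itB_0}B_0^{-j}g}_\infty\lesssim\jap{t}^{-3/2}\norm{g}_{W^{4,1}},\quad j=0,1,
\end{equation*}
see \cite{Br}. The theorem of Keel and Tao \cite{KT}, applied to dyadic frequency pieces, gives the endpoint estimates
\begin{equation*}
\norm{e^{itB_0}g}_{L^2_tL^6}\lesssim\norm{g}_{H^{5/6}},\qquad
\Bigl\|\int_0^te^{i(t-s)B_0}F(s)\,ds\Bigr\|_{L^2_tL^6\cap L^\infty_tH^{5/6}}\lesssim\norm{F}_{L^2_tW^{5/3,6/5}}.
\end{equation*}
These imply \eqref{str}--\eqref{disp1} for $V=0$; for $\abs{t}\leq1$ in \eqref{disp6} one uses $\cY\subset\cH\subset\cX$. Under Assumption~\ref{assump}(1), Yajima \cite{Ya} proved that the wave operators for the pair $(H,-\Delta)$ and their adjoints are bounded on $W^{j,q}$ for all integers $j\geq0$ and $1\leq q\leq\infty$. By duality they are bounded on $W^{-1,6}$ as well. The intertwining property then transfers the estimates to $BP_c$, as in \cite{BC}.

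Finally, Komech and Kopylova \cite{KK} proved under the same assumption that
\begin{equation*}
\norm{\jap{x}^{-s}e^{t\cL}P_c\bg}_{\cH}\lesssim\jap{t}^{-3/2}\norm{\jap{x}^s\bg}_{\cH},\qquad s>\tfrac52 .
\end{equation*}
With $s=3$, Young's inequality gives the term with $F_1$ in \eqref{led}. A $TT^*$ argument gives the term with $\bg$, and Minkowski's inequality then gives the term with $F_2$.

\end{document}
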